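\documentclass[a4paper,12pt,reqno]{amsart}

\usepackage{amsmath,amsthm,amssymb}
\usepackage[top=30truemm,bottom=30truemm,left=25truemm,right=25truemm]{geometry}

\newtheorem{thm}{Theorem}[subsection]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}

\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}

\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\bV}{\mathbb{V}}
\newcommand{\U}{\mathbf{U}}
\newcommand{\Ui}{\mathbf{U}^\imath}
\newcommand{\Uid}{\dot{\mathbf{U}}^\imath}
\newcommand{\bO}{\mathbf{O}}
\newcommand{\bu}{\mathbf{u}}
\newcommand{\bA}{\mathbf{A}}
\newcommand{\bS}{\mathbf{S}}
\newcommand{\bD}{\mathbf{D}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cM}{\mathcal{M}}
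\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\hK}{\widehat{K}}
\newcommand{\St}{\mathrm{St}}
\newcommand{\sHom}{\mathcal{H}om}
\newcommand{\sEnd}{\mathcal{E}nd}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Rep}{Rep}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Frac}{Frac}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\cl}{cl}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\trd}{trd}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\sgn}{sgn}

\begin{document}

\title[$\imath$Quantum groups at roots of unity]{A Lusztig character formula for $\imath$quantum groups at roots of unity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

\begin{abstract}
  Let $(\U,\Ui)$ be a quantum symmetric pair which quantizes a symmetric pair $(G,K)$ with $G$ simple.
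  We specialize the modified $\imath$quantum group at a root of unity whose order is prime to the order of the Weyl group and exceeds twice the Coxeter number of $K$.
  We prove that its category of finite-dimensional integrable modules is equivalent to that of Lusztig's quantum group of $K$.
  The equivalence preserves dimensions and decomposition numbers.
  Hence, the simple modules obey Lusztig's character formula for the affine Weyl group of $K$.
\end{abstract}

\section{Introduction}
\subsection{Quantum symmetric pairs}
Let $G$ be a simple, simply connected complex algebraic group, and $K$ the fixed-point subgroup of an involution of $G$.
The group $K$ has two quantizations.
One is its own Drinfeld--Jimbo quantum group.
The other is Letzter's $\imath$quantum group $\Ui$ \cite{Let99}, a coideal subalgebra of the quantum group $\U$ of $G$.
The latter quantizes the inclusion $K \subseteq G$, but it is not a Hopf subalgebra, and its generators are not adapted to a triangular decomposition of the Lie algebra of $K$.

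Bao and Wang \cite{BW18,BW21} constructed an integral form of the modified algebra $\Uid$, together with its $\imath$canonical basis.
Watanabe \cite{W23} proved that this basis is stable for all locally finite types, and in particular for all finite types.
Stability provides a natural category of integrable $\Uid$-modules at every value of $q$ (see Subsection \ref{subsect: integrable}).
Roots of unity are among the motivations for stability named in \cite{W23}.
The basic problem there is to determine the simple modules.

\subsection{Lusztig's character formula}
For ordinary quantum groups, the answer was conjectured by Lusztig \cite{Lus89}.
The simple characters are combinations of Weyl characters whose coefficients are, up to sign, values of Kazhdan--Lusztig polynomials of the affine Weyl group.
This was proved by Kazhdan--Lusztig \cite{KL} and Kashiwara--Tanisaki \cite{KT}.
Another proof was given by Arkhipov, Bezrukavnikov and Ginzburg \cite{ABG04}.

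\subsection{$\imath$Quantum groups at roots of unity}
Bao and Sale \cite{BSa21} constructed the quantum Frobenius morphism and the small $\imath$quantum group.
Bao and Song \cite{BS22} applied such specializations to symmetric subgroup schemes and Frobenius splittings.
Song and Zhang \cite{SZ26a,SZ26b} have studied quantum symmetric pairs and spaces at roots of unity along the lines of De Concini, Kac and Procesi.
In type $A\mathrm{III}$, Lai, Nakano and Xiang \cite{LNX22} reduced the $\imath$Schur algebras to $q$-Schur algebras of type $A$ under a separation condition on the parameters.
To our knowledge, the dimensions of the simple integrable modules have not been determined for a general type.

\subsection{Results}
Let $\zeta$ be a root of unity of order $\ell$.
Assume that $\ell$ is prime to the order of the Weyl group of $G$, and that $\ell > 2h_K$, where $h_K$ is the largest Coxeter number of a simple factor of $K$.
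Our main result, Theorem \ref{thm: main}, is an equivalence of abelian categories
\[
  \Rep^\imath_\zeta \simeq \Rep_\zeta(K)
\]
between the finite-dimensional integrable modules over the two quantizations of $K$.
It holds for every admissible pair, quasi-split or not, and it preserves dimensions and decomposition numbers.
Lusztig's character formula for $\imath$quantum groups follows (Corollary \ref{cor: character formula}).
The blocks and the extension groups of $\Rep^\imath_\zeta$ are also those of $\Rep_\zeta(K)$.

We have not tried to optimize the conditions on $\ell$, but some condition is necessary.
In type $A\mathrm{I}_1$ the group $K$ is a torus, whereas at $\zeta = \sqrt{-1}$ the generator of $\Ui$ acts on the three-dimensional Weyl module as a nonzero nilpotent operator.

\subsection{Strategy}
The universal $K$-matrix of Balagovi\'c and Kolb \cite{BK19,Kol20} relates $\Rep^\imath_\zeta$ to a category of twisted quantum Harish-Chandra bimodules.
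For generic $q$, this point of view is found in \cite{BBJ18,DM20}.
At $q=\zeta$, these bimodules form a family of categories over a twisted copy of $G$, and we identify $\Rep^\imath_\zeta$ with a summand of the fiber over the conjugacy class of the involution.
We then prove that near this class the corresponding family depends only on $K$ and $\ell$.

For the last step, we restrict to regular elements, where the family is described by Azumaya algebras, and compute translation functors there.
This idea is due to Bezrukavnikov and Riche \cite{BR22}, who used it for reductive groups in positive characteristic; see also \cite{AJS94,Los23}.
In our setting, both the Azumaya property and the central characters of $\Ui$-modules are deduced from one formula for partial quantum traces.

\subsection{Organization}
Section \ref{sect: qg} treats quantum groups and braided module categories.
In Section \ref{sect: qsp}, we compute central characters for quantum symmetric pairs and state the main theorem.
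Section \ref{sect: reduction} compares the Harish-Chandra bimodules of $G$ and $K$.
The proof of the main theorem is completed in Section \ref{sect: proof}.

\section{Quantum groups and braided module categories}\label{sect: qg}
In this section, we set up quantum groups with a diagram automorphism and prove two identities for partial traces.

\subsection{Quantum groups}
Let $G$ be a connected reductive group with maximal torus $T$, weight lattice $X$, Weyl group $W$, and half sum of positive roots $\rho_G$.
Let $\sigma$ be a diagram automorphism with $\sigma^2=1$.
We assume that $\sigma=1$ unless $G$ is simple and simply connected.
Fix a positive definite rational form $(,)$ on $X$, invariant under $W$ and $\sigma$.

The torus $T^\sigma$ has character group $\Lambda := X/(1-\sigma)X$, which we embed in $X^\sigma\otimes\mathbb{Q}$ by orthogonal projection.
Fix $d>0$ such that the form has values in $\frac1d\Z$ on $X$ and on $\Lambda$, and set $\cA := \C[q^{\pm1/d}]$.

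Let $\bO$ be Lusztig's integral form of the quantized coordinate algebra of $G$ over $\cA$.
For a field or a discrete valuation ring $\Bbbk$ over $\cA$, let $\cC_\Bbbk$ be the ribbon category of $\bO_\Bbbk$-comodules which are free of finite rank.
We write $c$ for the braiding and $\theta$ for the twist.
Up to the flip and a unitriangular factor, $c$ acts on a product of weight spaces of weights $\mu,\mu'$ by $v^{(\mu,\mu')}$.
Here $v$ is $q$ or $q^{-1}$, according to the choice of standard braiding.
The automorphism $\sigma$ defines a ribbon autoequivalence $V \mapsto V^\sigma$.

For $\nu\in\Lambda$, we denote by $V_\nu$ the $T^\sigma$-weight space of $V$, and set $\ch V := \sum_\nu \dim V_\nu\, e^\nu$.
Choose an indecomposable tilting module $T[\nu]$ whose highest weight restricts to an element of $W^\sigma\nu$.
Then,
\begin{equation}\label{eq: extremal}
  \text{\parbox{0.8\textwidth}{the elements of $W^\sigma\nu$ occur in $\ch T[\nu]$ with multiplicity $1$, and all the other weights are strictly shorter than $\nu$.}}
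\end{equation}
Let $v^\nu\in T^\sigma(\cA)$ denote the point $\mu\mapsto v^{(\mu,\nu)}$.

Set $Z := \C[X^\sigma]^{W^\sigma}$ and $\fc := \Spec Z$, and write $[t]\in\fc$ for the image of $t\in T^\sigma$.
Restriction to $T^\sigma\sigma$ identifies $\cO(G\sigma)^G$ with $Z$ (\cite{Spr06}).
If $V$ has a $\sigma$-equivariant structure $\sigma_V : V^\sigma\to V$, the traces of $\sigma_V$ on the weight spaces of $\sigma$-fixed weights define the twining character $\ch^\sigma V\in Z$.
The twining characters of the Weyl modules $V(\lambda)$ with $\lambda\in X^\sigma$ form a basis of $Z$, and Jantzen's formula \cite{Jan73} reads
\begin{equation}\label{eq: twining}
  \ch^\sigma V(\lambda) = \delta^{-1}\sum_{w\in W^\sigma}\sgn(w)e^{w(\lambda+\rho_G)}, \qquad \delta := \sum_{w\in W^\sigma}\sgn(w)e^{w\rho_G},
\end{equation}
where $\sgn$ is the sign character of the Coxeter group $W^\sigma$.

\subsection{Roots of unity}\label{subsect: roots of unity}
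Let $\ell>1$ be odd and prime to $|W|$, to $d$, and to the discriminant of $(,)$.
Specialize $q^{1/d}$ to a primitive $\ell$-th root of unity $\zeta^{1/d}$, and denote the resulting category by $\cC=\Rep_\zeta(G)$.
Let $R=\C[[\hbar]]$ be the completion of $\cA$ at this point.
We use the following facts (\cite{Lus93,DL94,APW91,And92,Lyu95}).
\begin{enumerate}
  \item The quantum Frobenius morphism embeds $\cO(G)$ in the center of $\bO_\zeta$, which is a projective $\cO(G)$-module of rank $\ell^{\dim G}$.
  The fiber at $1$ is dual to the small quantum group $\bu$, a pointed Hopf algebra with group $T[\ell]$ of group-like elements.
  The ribbon structure comes from $\bu$.
  The group $G$ acts on the spaces $\Hom_\bu(V,V')$, compatibly with composition and tensor products.
  We regard $G$-modules as objects of $\cC$ by Frobenius pull-back.
  \item The Steinberg module $\St := V((\ell-1)\rho_G)$ is projective in $\cC$ and over $\bu$.
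  Projective objects of $\cC$ are tilting.
  Tilting modules lift to $R$, and are closed under tensor products and duals.
  \item The Hopf algebra $\bu$ is factorizable.
  Thus, the two braidings identify the Drinfeld center of the category of $\bu$-modules with the category of $\bu\otimes\bu$-modules.
\end{enumerate}
At $q=\zeta$, the map $\nu\mapsto v^{2\nu}$ is a bijection from $\Lambda/\ell\Lambda$ to $T^\sigma[\ell]$.
By \eqref{eq: twining},
\begin{equation}\label{eq: Steinberg character}
  (\ch^\sigma\St)(t) = \delta(t^\ell)/\delta(t).
\end{equation}

\subsection{Braided module categories}
\begin{defi}
  A right $\cC_\Bbbk$-module category $\cN$ is \emph{$\sigma$-braided} if it is equipped with isomorphisms $e_{M,V}: M\otimes V\to M\otimes V^\sigma$, natural in $M\in\cN$ and $V\in\cC_\Bbbk$, such that
  \begin{align}
    e_{M\otimes V,V'} &= (1\otimes c_{V'^\sigma,V})(e_{M,V'}\otimes1)(1\otimes c_{V,V'}), \label{eq: braided 1}\\
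    e_{M,V\otimes V'} &= (e_{M,V}\otimes 1)\,e_{M\otimes V,V'}. \label{eq: braided 2}
  \end{align}
  A \emph{tangle morphism} $M\otimes V\to M\otimes V'$ is a linear combination of composites of morphisms $1\otimes\varphi$, with $\varphi$ in $\cC_\Bbbk$, and $e_{M,V_1}\otimes1_{V_2}$.
\end{defi}

Let $\tr_V:\End(M\otimes V)\to\End(M)$ denote the partial quantum trace.

\begin{lem}\label{lem: cyclicity}
  Let $g: M\otimes V\to M\otimes V'$ be a tangle morphism, and $f$ any morphism in the opposite direction.
  Then, we have $\tr_V(fg)=\tr_{V'}(gf)$.
\end{lem}

\begin{proof}
  The morphisms $g$ with this property are closed under composition and include those of the form $1\otimes\varphi$.
  By tracing out $V_2$ first, we are reduced to $g=e_{M,V}$.
  Let $\mathrm{coev}:\mathbf{1}\to V\otimes V^*$ and $\mathrm{ev}:V\otimes V^*\to\mathbf{1}$ be the maps which define the trace, and use the same letters for $V^\sigma$.
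  Naturality of $e$ and \eqref{eq: braided 2} give
  \[
    (g\otimes1)\,\mathrm{coev} = e_{M\otimes V^\sigma,V^*}^{-1}\,\mathrm{coev}, \qquad \mathrm{ev}\, e_{M\otimes V,V^*}^{-1} = \mathrm{ev}\,(g\otimes1).
  \]
  Since $e_{-,V^*}$ commutes with $f\otimes1$, we obtain $\mathrm{ev}(fg\otimes1)\mathrm{coev}=\mathrm{ev}(gf\otimes1)\mathrm{coev}$.
\end{proof}

Following \cite{Kol20}, for a $\sigma$-equivariant object $V$ we set
\[
  z_V := \tr_V\big((1\otimes\sigma_V)\,e_{M,V}\,(1\otimes\theta_V^{-1})\big)\in\End(M).
\]
This is natural in $M$, additive on exact sequences in $V$, and multiplicative in $V$ by \eqref{eq: braided 1} and \eqref{eq: braided 2}.
It vanishes for $V=V'\oplus V'^\sigma$ with the factors interchanged.
Hence, it depends only on $\ch^\sigma V$, and we obtain a homomorphism $f\mapsto z_f$ from $Z$ to the center of $\cN$.
By construction, $z_V$ factors through $M\otimes V\otimes V^*$.

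\begin{lem}\label{lem: trace formula}
  For $f\in Z$, $M\in\cN$ and $V\in\cC_\Bbbk$, we have $\tr_V(z_f|_{M\otimes V}) = z_{\mathcal{D}_Vf}|_M$, where
  \[
    (\mathcal{D}_Vf)(t) := \sum_{\nu\in\Lambda}\dim V_\nu\,\frac{\delta(tv^{2\nu})}{\delta(t)}\,f(tv^{2\nu}).
  \]
\end{lem}

\begin{proof}
  We may take $f=\ch^\sigma V(\lambda)$.
  By \eqref{eq: braided 1}, the closed $V$-strand in the ribbon graph of the left-hand side is a meridian of the $V(\lambda)$-strand.
  Such a meridian acts on $V(\lambda)$ by the scalar $\sum_\nu\dim V_\nu\,v^{2(\lambda+\rho_G,\nu)}$.
  By \eqref{eq: twining}, this is the eigenvalue of $\mathcal{D}_V$ on $f$.
\end{proof}

\subsection{Harish-Chandra bimodules}
Let $\cH_\Bbbk$ be the category of $\bO_\Bbbk$-comodules $M$ with a twisted half-braiding
\[
  \gamma_V: M\otimes V\to V^\sigma\otimes M,
\]
natural and multiplicative in $V\in\cC_\Bbbk$.
The matrix coefficients of $\gamma$ make $M$ an $\bO_\Bbbk$-module, so that the objects are twisted Yetter--Drinfeld modules.

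We can extend $\gamma$ to a tensor product of $M$ and $V'$ by using either $c_{V',V}$ or $c_{V,V'}^{-1}$.
Denote the results by $M\otimes V'$ and $M\otimes'V'$, respectively.
With the first action, $\cH_\Bbbk$ is $\sigma$-braided by
\[
  e_{M,V} := c_{V^\sigma,M}\,\gamma_V\,(1\otimes\theta_V).
\]
The second action and the inverse braiding give another central action $f\mapsto z'_f$ of $Z$.
We call $z$ and $z'$ the \emph{right} and the \emph{left} action.
On $M\otimes V$, the element $z'_f$ acts as $z'_f\otimes1$.

The forgetful functor has the left adjoint $V\mapsto\bA\otimes V$, where $\bA$ is the regular $\bO_\Bbbk$-module with the twisted adjoint coaction.
We recall the universal property of $\bA$ (\cite{BBJ18}, and \cite{KM23} for the twisted case).

\begin{prop}\label{prop: universal}
  If $P,P'\in\cC_\Bbbk$ are projective, then every morphism $\bA\otimes P\to\bA\otimes P'$ is a tangle morphism.
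  For an object $M$ of a $\sigma$-braided category, replacing $\bA$ by $M$ defines a module functor $\bA\otimes P\mapsto M\otimes P$ which commutes with $e$.
\end{prop}

\begin{proof}
  The space of morphisms is the space of comodule maps $P\to\bA\otimes P'$.
  The matrix coefficients of the $e_{\bA,V}$ exhibit $\bA$ as the coend of the objects $V\otimes(V^\sigma)^*$.
  Since $P$ is projective, our space is therefore spanned by the morphisms $(\mathrm{ev}\otimes1)(e_{\bA,V}\otimes1)\varphi$ with $\varphi:P\to V\otimes(V^\sigma)^*\otimes P'$, subject only to naturality in $V$.
  Relations \eqref{eq: braided 1} and \eqref{eq: braided 2} bring every tangle morphism to this form, and they hold for $M$ as well.
\end{proof}

A point $r$ of $T$ is a character of $\bO_\Bbbk$.
For $M\in\cH_\Bbbk$, the space $\Bbbk_r\otimes_{\bO_\Bbbk}M$ inherits a $\Lambda$-grading.
Let $M_{r,\nu}$ be its component of degree $\nu$.
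Thus, $(\bA\otimes V)_{r,\nu}=V_\nu$.
We also use this notation after extending scalars.

\begin{lem}\label{lem: HC projection}
  We have $z_f=z'_f$ on $\bA$.
  For $r\in T^\sigma$, the elements $z'_f$ and $z_f$ act on $M_{r,\nu}$ by $f(rpv^{-\nu})$ and $f(rpv^{\nu})$, respectively.
  Here $p=q^{\pm2\rho_G}$ is the point which defines the left quantum trace.
\end{lem}

\begin{proof}
  In the ribbon graph of $z_V$, slide the arc which crosses $M$ by $c$ past the coupon $\gamma_V$.
  This shows that $z_V$ is the left partial trace of $(\sigma_V\otimes1)\gamma_Vc_{V,M}$.
  Similarly, $z'_V$ is that of $(\sigma_V\otimes1)\gamma_Vc_{M,V}^{-1}$.
  The two agree on the generator $\mathbf{1}\to\bA$.

  In these expressions $\bO_\Bbbk$ acts last.
  Hence, in $M_{r,\nu}$ we can replace $\gamma_V$ by the diagonal action of $r$ on $V$.
  No nonzero sum of positive roots lies in $(1-\sigma)X$.
  Therefore, only the diagonal factor of $c^{\pm1}$ contributes to the trace, and the formulas follow.
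\end{proof}

\section{Quantum symmetric pairs and central characters}\label{sect: qsp}
In this section, $G$ is simple and simply connected, and short roots have square length $2$.
We take $d$ sufficiently divisible, with all its prime factors dividing $|W|$.
Let $\F$ be an algebraic closure of $\Frac\cA$.

\subsection{Quantum symmetric pairs}
Let $(I_\bullet,\tau)$ be an admissible pair, and $\Ui\subseteq\U$ the associated $\imath$quantum group.
We follow the notation of \cite{W23}, and take the parameters for which stability is proved there.
Thus, the generators attached to $i\in I_\circ$ are
\[
  B_i=F_i+\varsigma_iT_{w_\bullet}(E_{\tau(i)})K_i^{-1}, \qquad \varsigma_i\in\pm q^{\Z}.
\]
At $q=1$, the algebra $\Ui$ specializes to the enveloping algebra of the Lie algebra of a symmetric subgroup $K$, which is connected and reductive.
Set $\sigma:=\tau\tau_0$, where $\tau_0$ is the diagram automorphism induced by $-w_0$.
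The parameters are $\sigma$-invariant.

Write $\overline\lambda$ for the image of $\lambda\in X$ in $X^\imath=X/(1+w_\bullet\tau)X$.
The following is \cite[Corollary 3.2.4 and Proposition 4.1.3]{W23} for finite types.

\begin{prop}\label{prop: spherical}
  Over $\F$, the module $V(\lambda)$ is completely reducible as a $\Ui$-module.
  It contains the trivial module once if $\overline\lambda=0$, and does not contain it otherwise.
\end{prop}

The same criterion holds for $K$ by the Cartan--Helgason theorem.
Hence, the spaces $\Hom_{\Ui}(V,V')$ are flat at $q=1$ and specialize to $\Hom_K(V,V')$.
By lifting idempotents, the simple $\Ui$-modules occurring in $\U$-modules correspond bijectively to the simple $K$-modules, with the same dimensions and multiplicities.

\subsection{Integrable modules}\label{subsect: integrable}
Let $\bO^\imath$ be the image of $\bO$ in the $\cA$-dual of ${}_\cA\Uid$.
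It is a torsion-free quotient coalgebra of $\bO$.
We define $\Rep^\imath_\zeta$ to be the category of finite-dimensional $\bO^\imath_\zeta$-comodules.
It is a right $\cC$-module category.

Stability gives this category an intrinsic description ({\it cf.}\ \cite{BS22,W24}).
By \cite[Theorems 4.1.1 and 4.3.1]{W23}, each functional dual to an element of the $\imath$canonical basis $\dot{\mathbf{B}}^\imath$ is an integral matrix coefficient of one of the modules $V^\imath(\lambda,\mu;\nu)$ considered there.
Conversely, by stability and the integrability theorem of \cite{W24}, a matrix coefficient of a finite-dimensional $\U$-module vanishes on almost all elements of $\dot{\mathbf{B}}^\imath$.
Hence, these functionals form a basis of $\bO^\imath$.
In other words, $\Rep^\imath_\zeta$ consists of the finite-dimensional unital $\Uid_\zeta$-modules which are killed by almost all elements of $\dot{\mathbf{B}}^\imath$.

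\begin{lem}\label{lem: flat Hom}
  Let $V,V'\in\cC$ be tilting modules.
  Then, every morphism $V\to V'$ in $\Rep^\imath_\zeta$ lifts to a morphism $V_R\to V'_R$ of $\bO^\imath_R$-comodules.
\end{lem}

\begin{proof}
  By duality, we may assume that $V'=\mathbf{1}$.
  The integral Weyl module is generated over ${}_\cA\Uid$ by its highest weight vector (\cite{BW18,BW21}).
  Hence,
  \begin{equation}\label{eq: Weyl bound}
    \dim\Hom_{\Rep^\imath_\zeta}(V(\lambda),\mathbf{1})\le 1, \text{ and this space is zero unless } \overline\lambda=0.
  \end{equation}
  Since $V$ has a Weyl filtration, Proposition \ref{prop: spherical} shows that $\dim\Hom(V,\mathbf{1})$ at $\zeta$ is at most its generic value.
  The reduction of $\Hom(V_R,\mathbf{1})$ is a subspace of the generic dimension, so it is the whole space.
\end{proof}

\subsection{Universal $K$-matrix}
The next theorem collects results of \cite{BK19} and \cite{Kol20}.
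The integrality of $\Upsilon$ is due to \cite{BW18}.

\begin{thm}\label{thm: K-matrix}
  There are natural $\Ui$-linear isomorphisms $\cK_V:V\to V^\sigma$, defined over $\cA$, of the form $\cK=\Upsilon\xi T_{w_\bullet}^{-1}T_{w_0}^{-1}$, where $\Upsilon$ is the quasi-$K$-matrix and $\xi$ is diagonal on weight spaces.
  The maps
  \[
    e_{V,V'}:=c_{V'^\sigma,V}(\cK_{V'}\otimes1)c_{V,V'}
  \]
  satisfy $\cK_{V\otimes V'}=(\cK_V\otimes1)e_{V,V'}$, and their matrix coefficients with respect to $V'$ act on $V$ through a completion of $\Ui$.
\end{thm}

These matrix coefficients are thus functionals on $\bO^\imath$.
Hence, the categories of $\bO^\imath$-comodules, including $\Rep^\imath_\zeta$, are $\sigma$-braided.

At $q=1$, the operator $\cK$ is an element $g_1\in G$.
Conjugation by $\sigma g_1\in G\sigma$ is the involution which defines $K$.
This element is conjugate to $t_1\sigma$ for some $t_1\in T^\sigma$, and we identify $K$ with the centralizer of $t_1\sigma$.
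Then $T^\sigma$ is a maximal torus of $K$.
Let $\Phi\subseteq\Lambda$ be the root system of $K$, $W_K$ its Weyl group, $\rho$ the half sum of positive roots, and $\Lambda^+$ the set of dominant weights.
Let $V_K(\lambda)$ be the simple $K$-module of highest weight $\lambda$, and let $\chi(\nu)$, $\nu\in\Lambda$, denote the Weyl characters.
We write $w\cdot\nu:=w(\nu+\rho)-\rho$.

The stabilizer in $W^\sigma$ of the image of $t_1$ in $\Spec\C[X^\sigma]$ is $W_K$.
Near $t_1$, the function $\delta$ is a unit times the product of the positive roots of $K$.

\subsection{Central characters}
\begin{prop}\label{prop: central characters}
  There are a cocharacter $\eta$ of the center of $K$ and a labeling $V^\imath(\lambda)$, $\lambda\in\Lambda^+$, of the simple $\Ui$-modules occurring in $\cC_\F$ with the following properties.
  Set $s(q):=t_1\eta(q^{1/d})$.
  \begin{enumerate}
    \item The algebra $Z$ acts on $V^\imath(\lambda)$ through the point $[s(q)v^{2(\lambda+\rho)}]$.
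    \item We have $\dim V^\imath(\lambda)=\dim V_K(\lambda)$, the module $V^\imath(0)$ is trivial, and
    \[
      [V^\imath(\lambda)\otimes V:V^\imath(\lambda')]=[V_K(\lambda)\otimes V:V_K(\lambda')] \quad\text{for all } V\in\cC_\F.
    \]
  \end{enumerate}
\end{prop}

\begin{proof}
  Embed $\F$ in the field of Puiseux series at $q=1$.
  Limits below are taken as $q\to1$.

  \emph{Step 1.}
  At $q=1$, the tangle morphisms $V\to\mathbf{1}$ are the $G$-linear maps $V\to\cO(G\sigma)$ followed by evaluation at $\sigma g_1$.
  They exhaust $\Hom_K(V,\C)$, because the orbit of $\sigma g_1$ is closed.
  By Proposition \ref{prop: spherical} and duality, every $\Ui$-linear map between objects of $\cC_\F$ is therefore a tangle morphism.
  By Lemma \ref{lem: cyclicity}, the quantum trace of an idempotent with simple image $E$ depends only on $E$.
  Call it $d_E$; it tends to $\dim E$.

  Let $c_E\in\fc(\F)$ be the central character of $E$.
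  Write that of the trivial module as $[t_0]$, where $t_0=t_1v^{2\mu}$ tends to $t_1$ and $\mu$ has Puiseux coefficients.
  Lemma \ref{lem: trace formula} gives, for every virtual module $V$,
  \[
    \sum_E[V:E]\,d_E\,f(c_E)=(\mathcal{D}_Vf)(t_0).
  \]
  By \eqref{eq: extremal}, there is a virtual module $m_\nu$ whose character is the sum over the orbit $W^\sigma\nu$.
  Call $\nu$ generic if it avoids a suitable finite union of proper affine subspaces.
  If $\delta(t_0)$ were zero, then for $V=m_\nu$ with $\nu$ generic the right-hand side would involve derivatives of $f$.
  This is impossible.
  Hence, we obtain an identity of formal combinations of points of $\fc$:
  \begin{equation}\label{eq: measures}
    \sum_E[V:E]\,d_E\,c_E=\sum_\nu\dim V_\nu\,\frac{\delta(t_0v^{2\nu})}{\delta(t_0)}\,[t_0v^{2\nu}].
  \end{equation}
  Up to a factor tending to $1$, the fraction equals $D(\mu+\nu)/D(\mu)$, where $D(\nu):=\prod_{\alpha\in\Phi^+}\langle\alpha^\vee,\nu\rangle$.

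  \emph{Step 2.}
  Take $V=m_\nu$ with $\nu$ generic.
  Its restriction to $K$ is $\sum_{w\in W^\sigma}\chi(w\nu)$.
  So the left-hand side of \eqref{eq: measures} has $|W^\sigma|$ terms, while the right-hand side has $|W^\sigma|$ distinct points.
  Thus, $D(\mu+\nu)/D(\mu)$ tends to $D(\rho+w\nu)/D(\rho)$ for some $w\in W^\sigma$.
  One $w$ works for a Zariski dense set of $\nu$, so this holds as an identity of polynomials in $\nu$.
  Comparing linear factors, we see that $w$ preserves $\Phi$ and that $\langle\alpha^\vee,\mu\rangle$ tends to $\langle\alpha^\vee,w^{-1}\rho\rangle$ for each $\alpha\in\Phi$.
  After conjugating $t_0$ by $W_K$, we have
  \[
    \mu=\rho+\mu'+\mu'',
  \]
  where $\mu'$ lies in the span of $\Phi$ and tends to $0$, and $\mu''$ is $W_K$-invariant.

  \emph{Step 3.}
  The sets $\{[t_0v^{2(w\cdot\nu)}]\mid w\in W_K\}$ attached to different dot orbits are disjoint.
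  Call them clusters.
  For $\lambda\in\Lambda^+$, the total coefficient of the cluster of $\lambda$ in \eqref{eq: measures} tends to $[V:V_K(\lambda)]\dim V_K(\lambda)$.
  The number of $\lambda$ for which this is nonzero equals the number of $E$ with $[V:E]\ne0$.
  Hence, each such cluster contains $c_E$ for exactly one of these $E$, and all the other clusters contribute zero to \eqref{eq: measures}.

  Apply this to $V=m_\nu+m_{s_\alpha\cdot\nu}$, with $\alpha$ simple and $\nu$ generic.
  The two terms in the cluster of $\nu$ must cancel, so $s_\alpha(\mu+\nu)=\mu+s_\alpha\cdot\nu$.
  Therefore, $\mu'=0$, and each cluster is a single point.

  Let $V^\imath(\lambda)$ be the simple module with central character $[t_0v^{2\lambda}]$.
  We have shown that
  \[
    [V:V^\imath(\lambda)]\dim V^\imath(\lambda)=[V:V_K(\lambda)]\dim V_K(\lambda)
  \]
  for all $V$.
  By \eqref{eq: extremal}, each of the two multiplicities takes the value $1$ for some $V$.
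  Hence, the dimensions are equal.
  Lemma \ref{lem: trace formula} for $M=V^\imath(\lambda)$ now gives, in the limit,
  \[
    [V^\imath(\lambda)\otimes V:V^\imath(\lambda')]=\sum_{w\in W_K}\sgn(w)\dim V_{w\cdot\lambda'-\lambda}.
  \]
  This is Brauer's formula for $K$, and (2) follows.

  \emph{Step 4.}
  It remains to show that $y:=v^{2\mu''}$ is a monomial in $q^{1/d}$.
  We may assume that $K$ is not semisimple.
  Then $\sigma=1$, and $K$ is a Levi subgroup with one-dimensional center.
  The set $\Phi^+$ consists of the roots $\alpha$ of $G$ such that $\alpha(t_0)$ is a positive power of $v$.
  Consequently, if $w\in W$ sends $t_0$ to a Galois conjugate over $\Frac\cA$, or to a multiple by a central element of $G$, then $w$ preserves $\Phi^+$.
  Such a $w$ is either $1$ or inverts the connected center of $K$.

  Suppose that no $w\neq1$ preserves $\Phi^+$.
  Then $t_0$ is defined over $\Frac\cA$.
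  It is integral over $\cA$, since $[t_0]\in\fc(\cA)$.
  So $y\in T(\cA)$, and $y$ is a monomial.

  Otherwise, the pair is of tube type: $A\mathrm{I}_1$, $A\mathrm{III}$ with equal blocks, $B\mathrm{I}$ or $D\mathrm{I}$ with a factor $\mathfrak{so}_2$, $C\mathrm{I}$, $D\mathrm{III}_n$ with $n$ even, or $E\mathrm{VII}$.
  In each case, there is a $\tau$-fixed node $i\in I_\circ$ whose fundamental coweight $\varpi_i^\vee$ is minuscule.
  Set $a:=\exp(\pi\sqrt{-1}\varpi_i^\vee)$.
  Then $a^2$ is a nontrivial central element.
  Conjugation by $a$ negates $B_i$ and fixes the other generators, so it fixes $\Upsilon$ by the uniqueness of $\Upsilon$.
  Since $w_\bullet w_0\varpi_i^\vee=-\varpi_i^\vee$, we get $a\cK a^{-1}=a^2\cK$.
  Taking traces, we obtain $a^2t_0=wt_0$ for some $w\neq1$.
  As $wy=y^{-1}$, the point $y^2$ is constant.
  Hence, $y=1$.
\end{proof}

\subsection{Main theorem}
The module $V^\imath(\lambda)$ is an eigenspace of $Z$ in a $\U$-module in which it has multiplicity one.
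Hence, it is defined over $\Frac\cA$ and has an $\bO^\imath_R$-stable lattice.
Let $\Delta^\imath(\lambda)\in\Rep^\imath_\zeta$ be the reduction of such a lattice.
Its composition factors do not depend on the choice.

We define $\Rep_\zeta(K)$ by the form $(,)$ on $\Lambda$, and denote its Weyl modules and simple modules by $\Delta_K(\lambda)$ and $L_K(\lambda)$.
Let $h_K$ be the largest Coxeter number of a component of $\Phi$, with $h_K=1$ if $\Phi$ is empty.

\begin{thm}\label{thm: main}
  Assume that $\ell$ is prime to $|W|$ and that $\ell>2h_K$.
  Then, there is an equivalence of $\C$-linear abelian categories
  \[
    \Rep^\imath_\zeta\simeq\Rep_\zeta(K)
  \]
  which sends the class $[\Delta^\imath(\lambda)]$ to $[\Delta_K(\lambda)]$ for every $\lambda\in\Lambda^+$.
  In particular, it preserves dimensions.
\end{thm}

Let $L^\imath(\lambda)$ be the simple object corresponding to $L_K(\lambda)$.
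Set $W_\ell:=W_K\ltimes\ell\Z\Phi$, and let $w_K$ be the longest element of $W_K$.
Lusztig's formula for $K$ (\cite{KL,KT,ABG04}) now yields the following.

\begin{cor}\label{cor: character formula}
  The $L^\imath(\lambda)$, $\lambda\in\Lambda^+$, are the simple objects of $\Rep^\imath_\zeta$, and
  \[
    [\Delta^\imath(\lambda):L^\imath(\mu)]=[\Delta_K(\lambda):L_K(\mu)].
  \]
  If $0<\langle\alpha^\vee,\lambda+\rho\rangle<\ell$ for all $\alpha\in\Phi^+$, and $w\in W_\ell$ satisfies $w\cdot\lambda\in\Lambda^+$, then
  \[
    [L^\imath(w\cdot\lambda)]=\sum_{y\in W_\ell,\ y\cdot\lambda\in\Lambda^+}\sgn(yw)\,P_{w_Ky,\,w_Kw}(1)\,[\Delta^\imath(y\cdot\lambda)],
  \]
  where the $P_{x,x'}$ are the Kazhdan--Lusztig polynomials of $W_\ell$.
\end{cor}

\section{Reduction to the symmetric subgroup}\label{sect: reduction}
In this section, we return to the setting of Subsection \ref{subsect: roots of unity} and work at $q=\zeta$.
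First, we study the fibers of $\cH:=\cH_\zeta$ over $G\sigma$.
Then, we define a category $\cP$ of projective objects near a semisimple class and embed it in a category of vector bundles.
Finally, we show that the image depends only on the centralizer.

\subsection{Fibers}
An object of $\cH$ is a module over the twisted double $\bD$ of $\bO_\zeta$ and $\bu$, which is $\bO_\zeta\otimes\bu$ as a vector space.
The subalgebra $\cO(G)$ is central in $\bD$.
We identify $G$ with $G\sigma$ by $g\mapsto\sigma g$.
The algebra $Z_0:=\cO(G\sigma)^G$ acts on $\cH$, and both actions of $Z$ extend this action along the map $[t]\mapsto[t^\ell]$.

For a geometric point $x$ of $G\sigma$, let $\bD_x$ be the fiber of $\bD$.
It has dimension $\ell^{2\dim G}$.
The operations $\otimes$, $\otimes'$, $e$, $z$ and $z'$ make sense for $\bD_x$-modules.

\begin{lem}\label{lem: projective fibers}
  Let $M$ be a finite-dimensional $\bD_x$-module on which $z'_{\St}$ is invertible.
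  Then, $M\otimes P$ is projective and injective for each projective $P\in\cC$.
  If $z_{\St}$ is also invertible on $M$, then $M$ is projective and injective.
\end{lem}

\begin{proof}
  For $\bD_x$-modules $M$ and $N$, the twists cancel in $\Hom(M,N)$, and $\cO(G)$ acts on it through the point $1$.
  So $\Hom(M,N)$ is an object of the Drinfeld center of the category of $\bu$-modules.
  For any object $Q$ of this center,
  \[
    \Hom_{\bD_x}(M\otimes Q,N)=\Hom(Q,\Hom(M,N)).
  \]
  Hence, $M\otimes Q$ is projective if $Q$ is; dually, it is injective.
  By factorizability, this applies to $(M\otimes'(\St\otimes\St^*))\otimes P$.
  Since $z'_\St$ factors through $M\otimes'(\St\otimes\St^*)$, the module $M\otimes P$ is a direct summand of it.
  In the same way, $M$ is a summand of $M\otimes\St\otimes\St^*$ if $z_\St$ is invertible.
\end{proof}

Let $x=g\sigma$ with $g\in T^\sigma$.
By a graded $\bD_x$-module we mean one with a compatible $\Lambda$-grading which induces the action of $T^\sigma[\ell]\subseteq\bu$.
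The fiber at $x$ of an object of $\cH$ is graded.
For $r\in T^\sigma$ with $r^\ell=g$ and $\nu\in\Lambda$, let $\nabla(r,\nu)$ be the graded module coinduced from the character $(r,\nu)$ of the subalgebra generated by $\bO_\zeta$ and $T^\sigma[\ell]$.
It has dimension $\ell^{\dim G-n}$, where $n:=\dim T^\sigma$, and
\[
  \Hom(M,\nabla(r,\nu))=(M_{r,\nu})^*.
\]
Replacing $\nu$ by $\nu+\ell\kappa$ only shifts the grading.

\begin{lem}\label{lem: generic fiber}
  If $\delta(g)\neq0$, then $\bD_x$ is semisimple, and its simple graded modules are the $\nabla(r,\nu)$.
  These are pairwise non-isomorphic.
\end{lem}

\begin{proof}
  Semisimplicity follows from \eqref{eq: Steinberg character} and Lemma \ref{lem: projective fibers}.
  Translation by a point of $T$ identifies the fiber of $\bO_\zeta$ at $g$ with $\bu^*$.
  So its simple modules are the characters $r\in T$ with $r^\ell=g$.
  The group $T[\ell]$ moves them by $(1-\sigma)T[\ell]$, and each orbit meets $T^\sigma$ once.
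  Hence, each simple $\bD_x$-module embeds in one of the $\ell^{2n}$ ungraded modules $\nabla(r,\nu)$.
  Since $\ell^{2n}(\ell^{\dim G-n})^2=\dim\bD_x$, these are simple and distinct.
\end{proof}

\subsection{Completion}\label{subsect: completion}
Fix $s\in T^\sigma(\C)$, with $s=1$ unless $G$ is simple and simply connected.
Assume that $s\sigma$ and $x_0:=s^\ell\sigma$ have the same centralizer $K$ in $G$.
We use the notation $\Phi,W_K,\rho,h_K,W_\ell$ of Section \ref{sect: qsp} for this group, and assume that
\begin{equation}\label{eq: standing}
  \ell>2h_K, \qquad |\alpha|<2|\beta| \ \text{ for all } \alpha,\beta\in\Phi.
\end{equation}
The second condition holds for all symmetric subgroups of simple groups, where the ratio of lengths is at most $\sqrt3$.

Let $\cS$ be the completed local ring of $T^\sigma$ at $1$, and $t\in T^\sigma(\cS)$ the tautological point.
Set $x_t:=(st)^\ell\sigma$.
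By Luna's slice theorem \cite{Lun73}, evaluation at $x_t$ identifies the completion $\widehat Z_0$ of $Z_0$ at $x_0$ with $\cS^{W_K}$.
Moreover, the map $k\mapsto kx_0$ gives
\[
  G\sigma\times_{\Spec Z_0}\Spec\widehat Z_0\simeq G\times^K\hK,
\]
where $\hK$ is the base change of $K$ to the completion of $K/\!/K$ at $1$.
We regard $G$-equivariant sheaves on the left-hand side as $K$-equivariant sheaves on $\hK$.
The only closed orbit in $\hK$ is $\{1\}$.

Let $W_\lambda\subseteq W_K$ be the stabilizer of the class of $\lambda$ in $\Lambda/\ell\Lambda$.
Since $\ell$ is prime to $|W_K|$, averaging shows that each class has a representative which is fixed by $W_\lambda$.
So $W_\lambda$ is a parabolic subgroup, and $Z_\lambda:=\cS^{W_\lambda}$ is regular.
Fix such a representative for each $W_K$-orbit in $\Lambda/\ell\Lambda$, and let $\Lambda_0$ be the set of them.
Evaluation at the points $stv^{2\lambda}$ gives
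\[
  Z\otimes_{Z_0}\widehat Z_0\simeq\prod_{\lambda\in\Lambda_0}Z_\lambda.
\]
If $D_\lambda\in\cS$ denotes the product of the positive roots of $W_\lambda$, then
\begin{equation}\label{eq: local delta}
  \delta(stv^{2\lambda})\in D_\lambda\,\cS^\times, \qquad \delta((st)^\ell)\in D_0\,\cS^\times.
\end{equation}
In particular, $(\ch^\sigma\St)(s)\neq0$.

\begin{defi}
  Let $\bS$ be the summand of $\bA\otimes_{Z_0}\widehat Z_0$ on which $Z$ has the generalized character $[s]$.
  Let $\cP=\cP(G,\sigma,s)$ be the category of direct summands of the objects $\bS\otimes V$, $V\in\cC$.
  Let $\cM=\cM(G,\sigma,s)$ be the category of finitely generated objects of $\cH$ which are killed by the ideal of the orbit of $x_0$ and have left character $[s]$.
\end{defi}

The object $\bS$ is a summand of $\bS\otimes\St\otimes\St^*$.
Hence, each object of $\cP$ is a summand of a completion of $\bA\otimes P$ with $P$ projective.
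For $M,N\in\cP$, let $\sHom(M,N)$ be the space of $\bD\otimes_{Z_0}\widehat Z_0$-linear maps.
It is a summand of some $\Hom_\bu(P,N)$.
So it is an equivariant vector bundle on $\hK$, its fiber at $x$ is $\Hom_{\bD_x}(M_x,N_x)$, and its invariant sections form $\Hom_\cP(M,N)$.

We can view $\cM$ as the category of finite-dimensional $K$-equivariant $\bD_{x_0}$-modules with left character $[s]$.
Restriction to the closed orbit is a full functor $M\mapsto\overline M$ from $\cP$ to $\cM$.
It reflects isomorphisms, and its essential image consists of the projective objects.
The category $\cM$ has enough projectives, and by Lemma \ref{lem: projective fibers} they coincide with its injectives.

\subsection{Characters}
Consider the graded modules $\nabla_\nu:=\nabla(stp^{-1}v^\nu,\nu)$ over $\cS$, at the point $x_t$.
By Lemma \ref{lem: HC projection}, $\nabla_\nu$ has left character $[st]$ and right character $[stv^{2\nu}]$.
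By Lemma \ref{lem: generic fiber}, the generic fiber of $M\in\cP$ along $x_t$ is a direct sum $\bigoplus_\nu\nabla_\nu^{\oplus n_\nu}$.
We set
\[
  \ch M:=\sum_\nu n_\nu e^\nu.
\]
Since $(\bA\otimes V)_{r,\nu}=V_\nu$, we have $\ch(\bS\otimes V)=\ch V$.

\begin{lem}\label{lem: characters}\hfill
  \begin{enumerate}
    \item There is a total order on $\Lambda$ for which each $\nabla_\nu\otimes V$ has a filtration with successive quotients $\nabla_{\nu+\mu}\otimes V_\mu$, arranged in this order.
    In particular, $\ch(M\otimes V)=\ch M\cdot\ch V$.
    \item An element $w\in W_K$, acting on $\cS$ and by conjugation in $K$, transforms the generic fiber of $\nabla_\nu$ into that of $\nabla_{w\nu}$.
    In particular, $\ch M$ is $W_K$-invariant.
    \item We have $\sEnd(\bS)=\cO_{\hK}$, and each fiber $\bS_x$ is simple, projective and injective.
    \item If $M,N\in\cP$ and $\ch M=\ch N$, then $M\simeq N$.
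  \end{enumerate}
\end{lem}

\begin{proof}
  (1) By the tensor identity, $\nabla(r,\nu)\otimes V$ is coinduced from the tensor product of $(r,\nu)$ and $V$.
  The algebra $\bO_\zeta$ acts on $V$ through the braiding, hence triangularly.
  It acts on the layer of weight $\mu\in X$ by the character $v^\mu\in T[\ell]$.
  Modulo $(1-\sigma)T[\ell]$, this character depends only on the image of $\mu$ in $\Lambda$.
  The assertion follows from the exactness of coinduction.

  (2) The element $w$ induces a permutation $\pi$ of the index set $\Lambda$.
  It fixes $0$, satisfies $\pi(\ell\kappa)=\ell w\kappa$, and is compatible with $\otimes V$.
  Applying (1) and \eqref{eq: extremal} to $V=T[\nu'-\nu]$, we get $|\pi(\nu')-\pi(\nu)|\le|\nu'-\nu|$.
  The same holds for $\pi^{-1}$.
  So $\pi$ is an isometry fixing $0$.
  It is therefore linear, and equals $w$.

  (3) The bundle of algebras $\sEnd(\bS)$ has rank $1$, because $\ch\bS=1$.
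  By Lemma \ref{lem: projective fibers}, every submodule of $\bS_x$ is projective and injective.
  Since $\End(\bS_x)$ is one-dimensional, $\bS_x$ is simple.

  (4) Restrict all objects to $x_t$.
  The canonical map $\bS\to\nabla_0$ is nonzero on the closed fiber, and both sides have the same rank.
  By (3), it is an isomorphism.
  So $\bS\otimes V$ has the filtration in (1).
  We have $\End(\nabla_\nu)=\cS$ and $\Hom(\nabla_\nu,\nabla_{\nu'})=0$ for $\nu\ne\nu'$.
  Hence, this filtration is preserved by all graded endomorphisms, and every graded summand of $\bS\otimes V$ is filtered by modules $\nabla_\nu$ in the same order.

  Let $Q$ be an indecomposable graded summand, and $\nabla_\nu\subseteq Q$ the first step of its filtration.
  The weight $\nu$ is the extreme weight of $\ch Q$.
  The closed fiber of $Q$ is indecomposable and injective, so it is the injective hull of the closed fiber of $\nabla_\nu$.
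  Thus, $\nu$ determines $Q$, and the characters of the various $Q$ are linearly independent.

  It follows that $M_{x_0}\simeq N_{x_0}$ as graded modules.
  For each simple $L\in\cM$, the $K$-modules $\Hom_{\bD_{x_0}}(M_{x_0},L)$ and $\Hom_{\bD_{x_0}}(N_{x_0},L)$ then have the same character.
  So their invariants have the same dimension.
  Therefore, $\overline M\simeq\overline N$, and $M\simeq N$.
\end{proof}

\subsection{Regular locus}
The right action of $Z$ decomposes $\cP$ into summands $\cP_\lambda$, $\lambda\in\Lambda_0$.
The characters of objects of $\cP_\lambda$ are supported on $W_K\lambda+\ell\Lambda$.
Set
\[
  Y_\lambda:=\hK\times_{\Spec\widehat Z_0}\Spec Z_\lambda,
\]
and let $Y_\lambda^\circ$ be the preimage of the set of regular elements of $\hK$.

The logarithm identifies $\hK$ with the corresponding completion of the Lie algebra, so Kostant's results \cite{Kos63} apply.
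The scheme $Y_\lambda^\circ$ is smooth over $Z_\lambda$, and its complement has codimension at least $2$.
Restriction to the Kostant section identifies equivariant vector bundles on $Y^\circ_\lambda$ with representations of the regular centralizer on free $Z_\lambda$-modules.
This group scheme is flat, and becomes $T^\sigma$ over $\Frac\cS$.
Hence, such a bundle is determined by a free $Z_\lambda$-module together with its weight decomposition over $\Frac\cS$.
In particular,
\begin{equation}\label{eq: line bundles}
  \text{an equivariant line bundle on $Y^\circ_\lambda$ is determined by its generic weight.}
\end{equation}

\begin{prop}\label{prop: Azumaya}
  For each nonzero $M\in\cP_\lambda$, the algebra $\sEnd(M)$ is Azumaya over $Y_\lambda^\circ$.
\end{prop}

\begin{proof}
  By Lemma \ref{lem: characters} (3), the partial traces are maps $\sEnd(\bS\otimes V)\to\cO_{\hK}$.
  The proofs of Lemma \ref{lem: cyclicity} and Proposition \ref{prop: universal} apply equally to tangle morphisms built from $\bu$-linear maps $\varphi$.
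  These span $\sHom(\bS\otimes V,\bS\otimes V')$ over $\widehat Z_0$ if $V$ and $V'$ are projective.
  They do so in general, because $z_\St$ is invertible on $\bS$.
  Hence, the partial traces define a symmetric trace $\tr$ on all the algebras $\sEnd(M)$.

  By adjunction, the trace pairing between $\sHom(\bS\otimes V,M)$ and $\sHom(M,\bS\otimes V)$ is the composition pairing
  \[
    \sHom(\bS,M\otimes V^*)\times\sHom(M\otimes V^*,\bS)\to\cO_{\hK}.
  \]
  It is perfect on each fiber by Lemma \ref{lem: characters} (3).
  So $\tr$ defines a perfect form on $\sEnd(M)$.

  By Lemma \ref{lem: generic fiber}, $\sEnd(M)$ is generically central simple over $Y_\lambda$.
  Let $\trd$ be its reduced trace.
  On each simple factor of the geometric generic fiber, $\tr$ is a multiple of $\trd$, by a scalar independent of $M$.
  Lemma \ref{lem: trace formula} computes this scalar, and gives
  \[
    \tr(a)=\mathrm{Tr}_{Y_\lambda/\hK}\left(\frac{\delta(stv^{2\lambda})}{\delta(st)}\trd(a)\right).
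  \]
  By \eqref{eq: local delta}, the fraction is a unit times $D_\lambda/D_0$.
  So it generates the inverse different of $Z_\lambda$ over $\cS^{W_K}$.
  Hence, $\trd$ identifies $\sEnd(M)$ with its dual over $\cO(Y_\lambda)$.

  On the regular scheme $Y_\lambda^\circ$, the Cohen--Macaulay module $\sEnd(M)$ is locally free.
  Its discriminant is a unit, so it is Azumaya.
\end{proof}

Choose $M_\lambda\in\cP_\lambda$ such that $e^\lambda$ has coefficient $1$ in $\ch M_\lambda$; the component of $\bS\otimes T[\lambda]$ will do.
By Lemma \ref{lem: characters} (2), the generic projector $\varepsilon$ onto $\nabla_\lambda$ is defined over $\Frac Z_\lambda$.
For $M\in\cP_\lambda$, set
\[
  \bV(M):=\{f\in\sHom(M_\lambda,M)\mid f\varepsilon=f\}|_{Y^\circ_\lambda}.
\]

\begin{cor}\label{cor: Soergel functor}
  The sheaf $\bV(M)$ is an equivariant vector bundle.
  The multiplicity of $\kappa$ among its generic weights is the coefficient of $e^{\lambda+\ell\kappa}$ in $\ch M$.
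  For $M,N\in\cP_\lambda$, we have
  \[
    \sHom(M,N)=\Hom_{\cO_{Y^\circ_\lambda}}(\bV(M),\bV(N))
  \]
  as $K$-equivariant $\cO(\hK)$-modules.
\end{cor}

\begin{proof}
  \'Etale locally on $Y_\lambda^\circ$, the algebra $\sEnd(M_\lambda\oplus M\oplus N)$ is the endomorphism algebra of a sum of three vector bundles.
  The projector $\varepsilon$ defines a torsion-free quotient of rank one of the first bundle.
  Its double dual is a line bundle $\mathcal L$, as the base is regular.
  Then $\bV(M)$ and $\bV(N)$ are the other two bundles tensored with $\mathcal L^{-1}$.
  This proves the formula over $Y_\lambda^\circ$.
  It extends over the complement, because $\sHom(M,N)$ is locally free on $\hK$.
  The assertion on weights follows from the definition.
\end{proof}

The center of $K$ acts trivially on $Y_\lambda^\circ$, and decomposes $\bV(M)$ according to the class of $\kappa$ modulo $\Z\Phi$.
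By Corollary \ref{cor: Soergel functor}, $\cP$ therefore decomposes into blocks, where the characters in one block are supported on one $W_\ell$-orbit in $\Lambda$ for the unshifted action.
Let $\pr_\mu$ be the projection onto the block of $\mu$.

\subsection{Translation functors}
We now compare $\cP(G,\sigma,s)$ with $\cP(K,1,1)$, where $K$ carries the form $(,)$ on $\Lambda$.
The schemes $\hK$ and $Y_\lambda$ are the same for both.

\begin{thm}\label{thm: reduction}
  The categories $\cP(G,\sigma,s)$ and $\cP(K,1,1)$ have the same essential image under $\bV$.
  Hence, there is an equivalence between them which preserves $\ch$ and $\sHom$.
  It induces an equivalence $\cM(G,\sigma,s)\simeq\cM(K,1,1)$.
\end{thm}

\begin{proof}
  We describe the essential image in terms of $K$ and $\ell$ only.
  Let $A$ be the alcove defined by $0<\langle\alpha^\vee,\nu\rangle<\ell$ for $\alpha\in\Phi^+$.
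  For $\lambda,\mu\in\Lambda\cap\overline A$, define a functor on the block of $\lambda$ by
  \[
    T_\lambda^\mu:=\pr_\mu(-\otimes T[\mu-\lambda]).
  \]
  Suppose that $\mu$ lies in the closure of the facet of $\lambda$.
  For $w\in W_\ell$, we have $|w\lambda-\mu|\ge|\lambda-\mu|$, with equality only if $w\mu=\mu$ ({\it cf.}\ \cite[II.7]{Jan03}).
  By \eqref{eq: extremal} and Lemma \ref{lem: characters} (1), $T_\lambda^\mu$ sends each generic summand $\nabla_{w\lambda}$ to $\nabla_{w\mu}$.
  Likewise, $T_\mu^\lambda$ sends $\nabla_{w\mu}$ to the sum of the $\nabla_{w\lambda'}$, where $\lambda'$ runs over the orbit of $\lambda$ under the stabilizer of $\mu$.

  If $\mu$ lies on no wall $\langle\alpha^\vee,\nu\rangle=\ell$, set $Q_\mu:=T_0^\mu\bS$.
  Its character is the sum over $W_K\mu$.
  Since $\ell\Lambda\cap\Z\Phi=\ell\Z\Phi$, these weights are distinct modulo $\ell\Lambda$.
  So $\bV(Q_\mu)$ is a line bundle, which is determined by \eqref{eq: line bundles}.

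  Let $F$ be a functor of the form $\pr_{\mu'}(-\otimes V)$ on the block of such a $\mu$.
  It acts on the sheaves $\sHom$, because the center of $K$ acts trivially on them within a block.
  Over the regular locus, each object $M$ of the block is locally a direct sum of copies of $Q_\mu$.
  Hence,
  \[
    \bV(FM)\simeq\sHom(\bV(Q_\mu),\bV(M))\otimes_{\sEnd(Q_\mu)}\bV(FQ_\mu).
  \]
  So $F$ is determined by $\bV(FQ_\mu)$ with its action of $\sEnd(Q_\mu)$, which we call the \emph{kernel} of $F$.

  \emph{Step 1.}
  Let $\lambda\in A$.
  Consider $T_\lambda^\mu$ for any $\mu\in\Lambda\cap\overline A$, and $T_\mu^\lambda$ when $Q_\mu$ is defined.
  In both cases, the kernel is locally free over the regular locus of $\hK$ and has generic rank one over $Y_\lambda^\circ$.
  Hence, it is a line bundle on $Y^\circ_\lambda$.
  Its weight and the action of $Z_\mu$ on it are read off from the generic summands above.
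  By \eqref{eq: line bundles}, these kernels depend only on $K$ and $\ell$.

  \emph{Step 2.}
  An affine wall of $A$ need not meet $\Lambda$, so we cross it directly.
  Let $\alpha$ be the highest short root of a component of $\Phi$, and $s_0\in W_\ell$ the reflection in the wall $\langle\alpha^\vee,\nu\rangle=\ell$.
  By \eqref{eq: standing}, there is $k\ge0$ such that $\lambda:=2\rho+k\alpha$ satisfies $\langle\alpha^\vee,\lambda\rangle=\ell-1$.
  Then $\lambda\in A$ and $s_0\lambda=\lambda+\alpha$.
  Every other simple reflection of $W_\ell$ moves $\lambda$ by at least twice a root.
  Since $|w\lambda-\lambda|$ increases along the Bruhat order, \eqref{eq: standing} gives $|w\lambda-\lambda|>|\alpha|$ for $w\ne1,s_0$.
  Therefore, the functor
  \[
    \Theta:=\pr_\lambda(-\otimes T[\alpha])
  \]
  sends $\nabla_{w\lambda}$ to $\nabla_{w\lambda}^{\oplus m}\oplus\nabla_{ws_0\lambda}$, where $m:=\dim T[\alpha]_0$.

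  Let $B$ be the restriction of $\sHom(Q_\lambda,\Theta Q_\lambda)$ to the Kostant section.
  It is a free module of rank $m+1$ over $Z_\lambda=\cS$, acting on $\Theta Q_\lambda$.
  Its generic weights are $0$, with multiplicity $m$, and $-\alpha$.
  The tautological section $\log x$ of the Lie algebra of the centralizer acts on $B$.
  A constant multiple $y$ of it acts by $0$ on the first weight space and by $\alpha\in\cS$ on the second.

  As an equivariant vector bundle on $\hK$, the sheaf $\sHom(Q_\lambda,\Theta Q_\lambda)$ is isomorphic to $\cO_{\hK}\otimes E$, where $E$ is its fiber at $1$.
  All nonzero weights of $E$ are roots.
  By $\mathfrak{sl}_2$-theory, the kernel of a regular nilpotent element on $E$ has the dimension of the zero weight space.
  Thus, $y$ has the same rank at the closed point and at the generic point of the Kostant section.
  So its cokernel is free over $\cS^{W_K}$, hence over $\cS$.

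  Over $\cS$, the map $y$ has rank one and trace $\alpha$, and $\alpha$ lies in the maximal ideal.
  It follows that $m\ge1$, and that $B$ has a basis $b_0,\dots,b_m$ with
  \[
    yb_0=\alpha b_0+b_1, \qquad yb_i=0 \ \text{ for } i\geq1.
  \]
  The operator $y$ determines the generic weight decomposition.
  It also determines the action of $f\in\cS=\End(Q_\lambda)$, which is $f-\frac{f-s_\alpha f}{\alpha}\,y$.
  Hence, the kernel of $\Theta$ is the direct sum of a kernel depending only on $K$ and $\ell$, and of $m-1$ copies of the kernel of the identity functor.

  \emph{Step 3.}
  Call an object of $\cP$ \emph{Bott--Samelson} if it is obtained from $\bS$ by the functors in Steps 1 and 2.
  We have shown that the direct summands of sums of their images under $\bV$ depend only on $K$ and $\ell$.

  For each simple root $\beta$, the weight $2\rho-\beta\in\overline A$ lies on the wall of $s_\beta$ and on no other wall.
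  Thus, on characters in the block of $2\rho$, we can realize right multiplication by each $1+s_\beta$ and by each $m+s_0$.
  These elements generate the group ring of $W_\ell$.
  Starting from $Q_{2\rho}$ and ending with $T_{2\rho}^\mu$, we conclude that
  \begin{equation}\label{eq: span}
    \text{the characters of Bott--Samelson objects span } \mathbb{Q}[\Lambda]^{W_K}.
  \end{equation}
  By Lemma \ref{lem: characters} (4), each $M\in\cP$ satisfies $M^{\oplus k}\oplus N\simeq N'$ for some $k>0$ and some sums $N,N'$ of Bott--Samelson objects.
  This proves the first assertion.

  The second follows from Corollary \ref{cor: Soergel functor}.
  Taking $K$-invariants in the fibers of $\sHom$ at $1$, we obtain an equivalence between the projective objects of the two categories $\cM$.
  This gives the last assertion.
\end{proof}

\section{Integrable modules at roots of unity}\label{sect: proof}
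In this section, we identify $\Rep^\imath_\zeta$ with $\cM$ and deduce Theorem \ref{thm: main}.
We keep the setting of that theorem.

\subsection{The Steinberg module}
Let $s:=s(\zeta)$ be the specialization of the point in Proposition \ref{prop: central characters}.
Then $x_0=s^\ell\sigma=(t_1\sigma)^\ell$.
Since $(t_1\sigma)^2$ is central and $\ell$ is odd, the centralizer of $x_0$ is $K$.
The centralizer of $s\sigma$ contains $K$ and is contained in that of $x_0$.
So the assumptions of Subsection \ref{subsect: completion} hold.
Set $\lambda_0:=(\ell-1)\rho\in\Lambda^+$.

\begin{lem}\label{lem: iSteinberg}
  The $\bO^\imath_R$-comodule $T[\lambda_0]_R$ has a direct summand $\St^\imath_R$ which is a lattice in $V^\imath(\lambda_0)$.
  The algebra $Z$ acts on its reduction $\St^\imath$ through $[s]$.
\end{lem}

\begin{proof}
  Let $\St^\imath_R$ be the summand with generalized central character $[s]$ modulo $\hbar$.
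  By Proposition \ref{prop: central characters}, its generic constituents $V^\imath(\lambda)$ satisfy $\lambda=\lambda_0+\ell\kappa$ with $\kappa\in\Lambda$.
  Since $\lambda$ is dominant, so is $\kappa$.
  Hence, $|\lambda|>|\lambda_0|$ unless $\kappa=0$.
  By \eqref{eq: extremal}, only $V^\imath(\lambda_0)$ occurs, and it occurs once.
\end{proof}

On Frobenius pull-backs, the braiding is the flip.
So $\cK$ acts on them as an element $g\in G$, and $e_{M,E}=1\otimes g$ for all $M\in\Rep^\imath_\zeta$ and all $G$-modules $E$.

\begin{lem}\label{lem: Frobenius point}
  The element $x:=\sigma g$ is conjugate to $x_0$.
\end{lem}

\begin{proof}
  The trivial module has central character $[sv^{2\rho}]$.
  Restricting it to $Z_0$, we see that $x$ and $x_0$ have the same image in $\Spec Z_0$.
  So the closure of the orbit of $x$ contains the orbit $G/K$ of $x_0$.

  Let $E$ be the simple $G$-module of highest weight $\lambda$.
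  Each $G$-linear map $E\to\cO(G\sigma)$, followed by evaluation at $x$, is a tangle morphism $E\to\mathbf{1}$ in $\Rep^\imath_\zeta$.
  The pull-back of $E$ is a quotient of $V(\ell\lambda)$.
  By \eqref{eq: Weyl bound}, $E$ occurs at most once in the coordinate ring of the orbit closure of $x$, and only if $\ell\overline\lambda=0$.
  The torsion of $X^\imath$ is killed by $2$, so this means that $\overline\lambda=0$.
  All such modules already occur in $\cO(G/K)$.
  Hence, the orbit closure equals $G/K$.
\end{proof}

\subsection{The equivalence}
Proposition \ref{prop: universal}, applied to $\St^\imath$, extends to a right exact module functor on finitely generated objects of $\cH$.
By Lemmas \ref{lem: iSteinberg} and \ref{lem: Frobenius point}, it sends $\overline\bS$ to $\St^\imath$.
Let
\[
  \Psi:\cM\to\Rep^\imath_\zeta
\]
be its restriction to $\cM$.

\begin{prop}\label{prop: equivalence}
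  The functor $\Psi$ is an equivalence.
\end{prop}

\begin{proof}
  Let us first show that $\Psi$ is exact and faithful, by an argument of \cite{EO04}.
  By Lemma \ref{lem: projective fibers}, a short exact sequence in $\cM$ splits after tensoring with $\St$.
  Since $\Psi$ commutes with $\otimes\St$, it is exact.
  If $M\neq0$, then some $M\otimes V$ contains the simple object $\overline\bS$.
  So $\Psi(M)\neq0$.

  Next, let $V$ be tilting.
  The fiber of $\sHom(\bS,\bS\otimes V)$ at $1$ is a $K$-module with character $\sum_\kappa\dim V_{\ell\kappa}\,e^\kappa$.
  Hence,
  \[
    \dim\Hom_\cM(\overline\bS,\overline\bS\otimes V)=\sum_{w\in W_K}\sgn(w)\dim V_{\ell(w\rho-\rho)}=[V_K(\lambda_0)\otimes V:V_K(\lambda_0)].
  \]
  By Lemma \ref{lem: flat Hom}, Lemma \ref{lem: iSteinberg} and Proposition \ref{prop: central characters}, this number is $\dim\Hom(\St^\imath,\St^\imath\otimes V)$.
  By duality, $\Psi$ is fully faithful on projective objects.
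  Every object of $\cM$ has a presentation and a copresentation by projective objects.
  So $\Psi$ is fully faithful.

  The trivial module is the image of an endomorphism of $\St^\imath\otimes T[\lambda_0]^*$, so it lies in the essential image.
  Hence, $\Psi$ identifies the projective objects of $\cM$ with the direct summands of restrictions of projective objects $P\in\cC$.
  Let $\mathcal Q_R$ be the category of direct summands of the $\bO^\imath_R$-comodules $P_R$.
  By Lemma \ref{lem: flat Hom}, its reduction modulo $\hbar$ is the category of projective objects of $\cM$.

  Every object of $\Rep^\imath_\zeta$ is a subquotient of some $P$.
  So it remains to show that the essential image is closed under subobjects.
  Let $\omega$ be the composite of $\Psi$ and the forgetful functor to vector spaces.
  Since $\omega$ is exact and faithful, the subobjects of $M\in\cM$ are the subspaces of $\omega(M)$ stable under $\End(\omega)$.
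  It suffices to prove that each $a\in\End(\omega)$ is given by a functional on $\bO^\imath_\zeta$.

  By exactness, $\omega$ is a direct sum of functors $\Hom(Q,-)$ with $Q$ projective, finitely many of which are nonzero on a given object.
  By Nakayama's lemma, the forgetful functor on $\mathcal Q_R$ is the corresponding sum of the functors $\Hom(Q_R,-)$.
  So $a$ lifts to an endomorphism $\tilde a$ of this functor.
  In particular, $\tilde a$ defines a functional $\bO_R\to R$.

  On each $P_R$, the operator $\tilde a$ commutes with $\End_{\Ui}(P_R)$.
  By the double centralizer theorem over $\Frac R$, it acts there as an element of $\Uid$.
  Each element of $\bO_R$ is a matrix coefficient of some $P_R$.
  Hence, our functional factors through $\bO^\imath_R$, as required.
\end{proof}

\subsection{Decomposition numbers}
For $M\in\cP$, let $\Psi(\overline M)_R\in\mathcal Q_R$ be the lift of $\Psi(\overline M)$.
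Let $n_\lambda$ be the multiplicity of $V^\imath(\lambda)$ in its generic fiber, and set $\cl M:=\sum_\lambda n_\lambda\chi(\lambda)$.

\begin{prop}\label{prop: classes}
  For each $M\in\cP$, we have $\cl M=\ch M\cdot\chi(\lambda_0)$.
\end{prop}

\begin{proof}
  Let $\Sigma\subseteq\Lambda$ be the support of $\ch M$.
  We first show that
  \begin{equation}\label{eq: support}
    n_\lambda\neq0 \quad\Longrightarrow\quad \lambda-\lambda_0\in W_\ell\Sigma.
  \end{equation}
  Write $M$ as the image of an idempotent in $\End(\bS\otimes P)$ with $P$ projective.
  Let $\mathbf E$ be the completion of $\End_{\cH_R}(\bA\otimes P_R)$ at the point $(\zeta,[s])$ for the left action of $R\otimes Z$.
  It is finite over $\cS^{W_K}[[\hbar]]$, and $\mathbf E/\hbar\mathbf E=\End(\bS\otimes P)$.
  So the idempotent lifts to an idempotent $\varepsilon\in\mathbf E$.

  The algebra $\mathbf E$ acts on the free $\cS[[\hbar]]$-module
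  \[
    \bigoplus_\nu(\bA\otimes P_R)_{stp^{-1}v^\nu,\,\nu}.
  \]
  This action is faithful modulo $\hbar$ by Lemma \ref{lem: generic fiber}, hence faithful.
  The idempotent $\varepsilon$ kills the components with $\nu\notin\Sigma$.
  By Lemma \ref{lem: HC projection}, we obtain
  \[
    \varepsilon\prod_{\nu\in\Sigma}\big(z_f-f(stv^{2\nu})\big)=0 \quad\text{for all } f\in Z.
  \]
  The product lies in $\mathbf E$, because $\Sigma$ is $W_K$-stable.

  Now apply Proposition \ref{prop: universal} to $\St^\imath_R$.
  This specializes the left character $[st]$ to $[s(q)v^{2\ell\rho}]$, and sends $\varepsilon$ to an idempotent with image $\Psi(\overline M)_R$.
  By Proposition \ref{prop: central characters} (1), $n_\lambda\neq0$ forces $\lambda+\rho\in W_K(\ell\rho+\Sigma)$.
  This proves \eqref{eq: support}.

  The asserted formula holds for $M=\bS$.
  It is preserved by $\otimes V$, by Proposition \ref{prop: central characters} (2) and Lemma \ref{lem: characters} (1).
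  It is preserved by the projections $\pr_\mu$, by \eqref{eq: support} and Brauer's formula.
  So it holds for all Bott--Samelson objects.
  By \eqref{eq: span} and Lemma \ref{lem: characters} (4), it holds for all $M$.
\end{proof}

\begin{proof}[Proof of Theorem $\ref{thm: main}$]
  The arguments of this section also apply to the group $K$ and the trivial involution.
  In that case, $\Ui$ is the whole quantum group of $K$, the $K$-matrix is the ribbon twist, and $s(q)=g=1$.
  Lemma \ref{lem: flat Hom} and Proposition \ref{prop: central characters} become standard properties of tilting modules and Weyl modules.
  Hence, Proposition \ref{prop: equivalence} and Theorem \ref{thm: reduction} give
  \[
    \Rep^\imath_\zeta\simeq\cM(G,\sigma,s)\simeq\cM(K,1,1)\simeq\Rep_\zeta(K).
  \]

  Let $L^\imath$ and $L$ be corresponding simple objects at the two ends.
  Their projective covers come from objects of the two categories $\cP$ with the same character $\ch M$.
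  By Brauer reciprocity, $[\Delta^\imath(\lambda):L^\imath]$ is the multiplicity of $V^\imath(\lambda)$ in the lift of the projective cover of $L^\imath$.
  By Proposition \ref{prop: classes}, this is the coefficient of $\chi(\lambda)$ in $\ch M\cdot\chi(\lambda_0)$.
  The same computation gives $[\Delta_K(\lambda):L]$.
  So the equivalence sends $[\Delta^\imath(\lambda)]$ to $[\Delta_K(\lambda)]$.

  The latter classes form a basis of the Grothendieck group, and $\dim\Delta^\imath(\lambda)=\dim\Delta_K(\lambda)$ by Proposition \ref{prop: central characters}.
  Therefore, the equivalence preserves dimensions.
\end{proof}

\begin{thebibliography}{APW91}

\bibitem[And92]{And92} H. H. Andersen, Tensor products of quantized tilting modules, Comm. Math. Phys. 149 (1992).

\bibitem[AJS94]{AJS94} H. H. Andersen, J. C. Jantzen, and W. Soergel, Representations of quantum groups at a $p$th root of unity and of semisimple groups in characteristic $p$: independence of $p$, Ast\'erisque 220 (1994).

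\bibitem[APW91]{APW91} H. H. Andersen, P. Polo, and K. Wen, Representations of quantum algebras, Invent. Math. 104 (1991).

\bibitem[ABG04]{ABG04} S. Arkhipov, R. Bezrukavnikov, and V. Ginzburg, Quantum groups, the loop Grassmannian, and the Springer resolution, J. Amer. Math. Soc. 17 (2004).

\bibitem[BK19]{BK19} M. Balagovi\'c and S. Kolb, Universal K-matrix for quantum symmetric pairs, J. Reine Angew. Math. 747 (2019).

\bibitem[BSa21]{BSa21} H. Bao and T. Sale, Quantum symmetric pairs at roots of 1, Adv. Math. 380 (2021).

\bibitem[BS22]{BS22} H. Bao and J. Song, Symmetric subgroup schemes, Frobenius splittings, and quantum symmetric pairs, arXiv:2212.13426.

\bibitem[BW18]{BW18} H. Bao and W. Wang, Canonical bases arising from quantum symmetric pairs, Invent. Math. 213 (2018).

\bibitem[BW21]{BW21} H. Bao and W. Wang, Canonical bases arising from quantum symmetric pairs of Kac--Moody type, Compos. Math. 157 (2021).

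\bibitem[BBJ18]{BBJ18} D. Ben-Zvi, A. Brochier, and D. Jordan, Quantum character varieties and braided module categories, Selecta Math. 24 (2018).

\bibitem[BR22]{BR22} R. Bezrukavnikov and S. Riche, Hecke action on the principal block of a semisimple algebraic group, Compos. Math. 158 (2022).

\bibitem[DM20]{DM20} K. De Commer and M. Matassa, Quantum flag manifolds, quantum symmetric spaces and their associated universal K-matrices, Adv. Math. 366 (2020).

\bibitem[DL94]{DL94} C. De Concini and V. Lyubashenko, Quantum function algebra at roots of 1, Adv. Math. 108 (1994).

\bibitem[EO04]{EO04} P. Etingof and V. Ostrik, Finite tensor categories, Mosc. Math. J. 4 (2004).

\bibitem[Jan73]{Jan73} J. C. Jantzen, Darstellungen halbeinfacher algebraischer Gruppen und zugeordnete kontravariante Formen, Bonner Math. Schriften 67 (1973).

\bibitem[Jan03]{Jan03} J. C. Jantzen, Representations of Algebraic Groups, second edition, Amer. Math. Soc., 2003.

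\bibitem[KT]{KT} M. Kashiwara and T. Tanisaki, Kazhdan--Lusztig conjecture for affine Lie algebras with negative level I, II, Duke Math. J. 77 (1995), 84 (1996).

\bibitem[KL]{KL} D. Kazhdan and G. Lusztig, Tensor structures arising from affine Lie algebras I--IV, J. Amer. Math. Soc. 6 (1993), 7 (1994).

\bibitem[KM23]{KM23} C. Keller and L. M\"uller, Finite symmetries of quantum character stacks, Theory Appl. Categ. 39 (2023).

\bibitem[Kol20]{Kol20} S. Kolb, Braided module categories via quantum symmetric pairs, Proc. Lond. Math. Soc. 121 (2020).

\bibitem[Kos63]{Kos63} B. Kostant, Lie group representations on polynomial rings, Amer. J. Math. 85 (1963).

\bibitem[LNX22]{LNX22} C.-J. Lai, D. K. Nakano, and Z. Xiang, On $q$-Schur algebras corresponding to Hecke algebras of type B, Transform. Groups 27 (2022).

\bibitem[Let99]{Let99} G. Letzter, Symmetric pairs for quantized enveloping algebras, J. Algebra 220 (1999).

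\bibitem[Los23]{Los23} I. Losev, Quantum category O vs affine Hecke category, preprint, 2023.

\bibitem[Lun73]{Lun73} D. Luna, Slices \'etales, M\'em. Soc. Math. France 33 (1973).

\bibitem[Lus89]{Lus89} G. Lusztig, Modular representations and quantum groups, Contemp. Math. 82 (1989).

\bibitem[Lus93]{Lus93} G. Lusztig, Introduction to Quantum Groups, Birkh\"auser, 1993.

\bibitem[Lyu95]{Lyu95} V. Lyubashenko, Invariants of 3-manifolds and projective representations of mapping class groups via quantum groups at roots of unity, Comm. Math. Phys. 172 (1995).

\bibitem[SZ26a]{SZ26a} J. Song and W. Zhang, Representations of quantum symmetric pairs at roots of unity, arXiv:2601.19670.

\bibitem[SZ26b]{SZ26b} J. Song and W. Zhang, Quantum symmetric spaces at roots of 1, arXiv:2610.25624.

\bibitem[Spr06]{Spr06} T. A. Springer, Twisted conjugacy in simply connected groups, Transform. Groups 11 (2006).

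\bibitem[W23]{W23} H. Watanabe, Stability of $\imath$canonical bases of locally finite type, Transform. Groups; numbering as in the arXiv version of June 2023.

\bibitem[W24]{W24} H. Watanabe, Integrable modules over quantum symmetric pair coideal subalgebras, preprint, 2024.

\end{thebibliography}

\end{document}
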